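# Tame inertia and the dynamical Mordell–Lang conjecture for products of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the dynamical Mordell–Lang conjecture for every endomorphism of $(\mathbb P^1)^r$ in characteristic zero, with no restriction on the maps, the point or the subvariety. We also prove it for coordinatewise maps on products of arbitrary curves, and for fibrewise étale maps over a coordinatewise map of $(\mathbb P^1)^r$. Following König, we use inertia to construct elements of arboreal Galois groups and then apply Chebotarev's theorem.

## 1. Introduction

Let $k$ be an algebraically closed field of characteristic $0$. Varieties are quasi-projective, and $f^n$ denotes the $n$-th iterate of $f$.

An endomorphism $\Phi$ of a $k$-variety $X$ **satisfies DML** if, for every $x\in X(k)$ and every closed $V\subseteq X$, the set
$$\{n\ge 0:\Phi^n(x)\in V\}$$
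is the union of a finite set and finitely many arithmetic progressions. The dynamical Mordell–Lang conjecture of Ghioca and Tucker [GT] asserts that this always holds. One of its most studied cases is that of *split maps*
$$F(z_1,\dots,z_r)=(f_1(z_1),\dots,f_r(z_r))\quad\text{on }(\mathbb P^1)^r.$$

### Previous results

* Bell, Ghioca and Tucker [BGT1], extending Bell [Be], proved DML for étale maps.
* Benedetto, Ghioca, Kurlberg and Tucker [BGKT2] treated curves under $(f,\dots,f)$ over $\overline{\mathbb Q}$, when $f$ has no non-exceptional periodic critical point. They also treated arbitrary subvarieties for certain quadratic polynomials over $\mathbb Q$. For general split maps they showed that the returns outside the progressions are very sparse [BGKT1].
* Benedetto, Ghioca, Hutz, Kurlberg, Scanlon and Tucker [B+] proved DML for split maps over number fields when **at most one** critical point, among all the $f_i$ together, has infinite orbit.
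* Xie [X] proved DML for polynomial endomorphisms of $\mathbb A^2$ over $\overline{\mathbb Q}$, and deduced the case of curves under split **polynomial** maps. The plane theorem was later extended to $\mathbb C$.
* A recent preprint of Yang and Zheng treats split maps on the product of an affine curve and a projective curve over $\overline{\mathbb Q}$.

This account is from memory, without access to the literature. To my knowledge the split case was open even for two rational functions over $\mathbb Q$, and for surfaces in $\mathbb A^3$ under three polynomials.

### New results

**Theorem A.** *Every split endomorphism of $(\mathbb P^1_k)^r$ satisfies DML.*

This is the case $\pi=\mathrm{id}$ of the following.

**Theorem B.** *Let $F$ be a split endomorphism of $(\mathbb P^1_k)^r$, with $r\geq0$. Let $X$ be a variety of pure dimension and $\pi:X\to(\mathbb P^1)^r$ a smooth morphism. Let $\Phi:X\to X$ satisfy $\pi\circ\Phi=F\circ\pi$, and suppose that the induced maps of fibres $X_b\to X_{F(b)}$ are étale. Then $\Phi$ satisfies DML.*

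**Corollary C.** *The following maps satisfy DML:*

1. *every endomorphism of $(\mathbb P^1_k)^r$;*
2. *every map $f_1\times\dots\times f_r\times g$ on $C_1\times\dots\times C_r\times Y$, where $f_i$ is any endomorphism of an irreducible curve $C_i$, and $g$ is an étale endomorphism of a smooth irreducible variety $Y$.*

**Corollary D.** *Let $f,g\in\mathbb C(z)$ have the same degree $d\ge2$. If some orbit of $f$ has infinite intersection with some orbit of $g$, then $f^b=g^b$ for some $b\ge1$.*

Corollary D extends the theorem of Ghioca, Tucker and Zieve [GTZ] from polynomials to all rational functions. The existence of a common iterate was known, even for unequal degrees, for polynomials (by the same authors) and for "tame" rational functions (Pakovich [Pa]).

The new arithmetic input takes the following form over number fields. The result of [B+] allows only one $c_i$ with infinite orbit.

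**Theorem E.** *Let $K$ be a number field and let $f_1,\dots,f_r\in K(z)$ have degree at least $2$, with repetitions allowed. Let $c_i\in\mathbb P^1(K)$ be a non-periodic critical point of $f_i$. Then there is a positive density set of primes modulo which no $c_i$ is periodic under $f_i$.*

### The idea and its sources

The $p$-adic method of Skolem, as developed in [Be, BGT1], proves DML once one finds a prime modulo which the orbit eventually avoids the critical points. By an argument of [B+], it suffices to find one Galois element with no fixed point among the $N$-th preimages of certain points. In [B+] that element is a Frobenius element at a prime where these points are not periodic. For several critical points with infinite orbit, no such prime was known to exist in general.

König's idea [K], which builds on [Br+], is that a prime at which a critical orbit meets the root of a preimage tree supplies an inertia element with a controlled action on that tree. Chebotarev's theorem turns this into information about other primes.

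We apply this idea with **the critical point itself as the root**. Fix any sufficiently large prime.

* If the critical point is not periodic modulo this prime, Frobenius fixes no infinite branch of the tree.
* If it is periodic, then the critical orbit meets the root. The only branches that a lift of a power of Frobenius could fix then generate fields containing tame Kummer towers, on which inertia acts nontrivially.

A suitable power of Frobenius multiplied by an inertia generator handles both cases, for all the maps and critical points at once. Kummer towers in local preimage fields also appear in [In, AHPW].

## 2. Conventions and quoted results

A bar over a point or a map denotes reduction. A rational function of degree $d\geq 1$ has *good reduction* over a domain $R$ if it is given by two forms $G_0,G_1\in R[S,T]$ of degree $d$ with unit resultant. Its reductions then have degree $d$, its iterates have good reduction, and reduction commutes with evaluation.

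We use the following elementary fact.

**(2.1)** *Suppose that $f$ has good reduction over $R$, and that $a$ and all points of $f^{-1}(a)$ lie in $R\cup\{\infty\}$. Then, modulo any maximal ideal, every point of $\bar f^{-1}(\bar a)$ is the reduction of a point of $f^{-1}(a)$.*

Indeed, the form $G_0-aG_1$ (or $G_1$, if $a=\infty$) factors over $R$ as $cT^j\prod(S-\alpha T)$, and its reduction is nonzero.

Let $K$ be a finitely generated field of characteristic $0$. A *model* of $K$ is a finitely generated subring $R$ with fraction field $K$. Its residue fields at maximal ideals are finite. To *shrink* $R$ is to invert a nonzero element.

After shrinking, $R$ is smooth over $\mathbb Z$. Given a finite extension $K'/K$, further shrinking makes the integral closure $R'$ of $R$ in $K'$ finite étale over $R$, and makes any given finitely many elements of $K'^\times$ units of $R'$.

Besides standard spreading out, the proof of Theorem B uses three results.

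**Chebotarev's theorem** [Se, Theorem 7]. *Let $R$ be a model of $K$, smooth over $\mathbb Z$. Let $K'/K$ be finite Galois with $R'/R$ étale, and let $\sigma\in\operatorname{Gal}(K'/K)$. Consider the maximal ideals $\mathfrak m\subset R$ lying under some maximal ideal $\mathfrak m'\subset R'$ with*
$$\sigma(y)\equiv y^{\#(R/\mathfrak m)}\pmod{\mathfrak m'}\qquad\text{for all }y\in R'.$$
*They form a set of positive Dirichlet density. In particular, such ideals exist.*

For the other two, let $W$ be the ring of integers of a finite unramified extension of $\mathbb Q_p$. Write $W\langle u\rangle$ for the ring of power series over $W$ whose coefficients tend to $0$.

**Interpolation theorem** (Poonen [Po, Theorem 1]). *Let $p\ge3$ and $u=(u_1,\dots,u_D)$. If $H\in W\langle u\rangle^D$ satisfies $H(u)\equiv u \pmod p$ coefficientwise, then there is $G\in W\langle u,s\rangle^D$ with $G(u,n)=H^n(u)$ for all integers $n\ge0$.*

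**Strassmann's theorem.** *A nonzero one-variable series in $W\langle s\rangle$ has finitely many zeros in $W$.*

## 3. The local construction

Let $L/\mathbb Q_p$ be a finite extension with ring of integers $\mathcal O_L$, uniformizer $\varpi$ and residue field $\mathbb F_q$. Let $v$ be the valuation on an algebraic closure $\overline L$ with $v(\varpi)=1$, and put $\mathfrak M=\{z\in\overline L:v(z)>0\}$. For $y,z\in\overline L^\times$, write $y\sim z$ if $y/z\in1+\mathfrak M$.

A *backward orbit* of $a$ under $f$ is a sequence $(\alpha_n)_{n\ge0}$ with $\alpha_0=a$ and $f(\alpha_{n+1})=\alpha_n$.

**Lemma 3.1.** *Let $f\in L(z)$ have good reduction, and let $L\subseteq E\subseteq\overline L$ be a field with finite residue field. Suppose that $a$ has a backward orbit $(\alpha_n)$ in $\mathbb P^1(E)$. Then $\bar a$ is periodic under $\bar f$. If $m$ is its period, then $\bar\alpha_{mn}=\bar a$ for all $n$.*

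*Proof.* Some value occurs infinitely often among the $\bar\alpha_n$. That value is periodic, and every $\bar\alpha_n$ is a forward image of it. Hence all the $\bar\alpha_n$ lie on one cycle. Since $\bar f^m$ is the identity on this cycle, $\bar\alpha_{mn}=\bar f^{mn}(\bar\alpha_{mn})=\bar a$. ∎

**Lemma 3.2.** *Let $f\in L(z)$ have good reduction and degree $d$, with $2\le d<p$. Let $a\in\mathbb P^1(L)$ be a non-periodic critical point such that $\bar a$ is periodic. Then there are a prime $\ell\ne p$ and an integer $s\ge1$ with the following property.*

*If $L\subseteq E\subseteq\overline L$ is a field with finite residue field and $a$ has a backward orbit in $\mathbb P^1(E)$, then $\varpi^s$ is an $\ell^j$-th power in $E$ for every $j\geq 1$.*

*Proof.* Let $m$ be the period of $\bar a$, and put $g=f^m$.

*Step 1: coordinates.* Conjugating by an element of $\mathrm{PGL}_2(\mathcal O_L)$, first assume that $a=0$. Since $\bar g(0)=0$, we can write $g=P/Q$ with $P,Q\in\mathcal O_L[z]$, where $Q(0)$ is a unit and $v(P(0))>0$. Since $a$ is critical, $g'(0)=0$, and so $v(P'(0))>0$. Hensel's lemma applied to $P(z)-zQ(z)$ gives a fixed point of $g$ in $\varpi\mathcal O_L$.

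Translate this fixed point to $0$. This does not change $\bar g$. Now $a\in\varpi\mathcal O_L$, and $a\ne0$ because $a$ is not periodic. On $\mathfrak M$ we have a convergent expansion
$$g(z)=\sum_{i\ge1}b_iz^i,\qquad b_i\in\mathcal O_L .$$

Let $e$ be the least index for which $b_e$ is a unit. It is the local degree at $0$ of the nonconstant map $\bar g$. We have $e\ge2$ because $\bar g'(0)=0$. Moreover, $e$ is a product of local degrees of $\bar f$, each at most $d<p$. Thus $p\nmid e$. Let $\ell$ be a prime factor of $e$.

*Step 2: valuations.* Let $0\ne z\in\mathfrak M$. The terms $b_iz^i$ with $i<e$ have valuation at least $1+v(z)$. The term with $i=e$ has valuation $e\,v(z)$. The later terms have valuation at least $(e+1)v(z)$. Therefore
$$v(g(z))\ \ge\ \min\{1+v(z),\,e\,v(z)\}\ \ge\ v(z)+\min\{1,v(z)\}.\tag{3.1}$$
If $v(g(z))\le1$, the first inequality forces $e\,v(z)\le1$. The term with $i=e$ then has strictly smaller valuation than all the others. Thus
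$$v(g(z))\le1\quad\Longrightarrow\quad g(z)\sim b_ez^e.\tag{3.2}$$

*Step 3: choice of $s$.* Put $n_0=v(a)$, a positive integer. The set $\Sigma=g^{-n_0}(a)\cap\mathfrak M$ is finite and does not contain $0$.

Each $\beta\in\Sigma$ has positive rational valuation, and $\overline{\mathbb F}_p^\times$ is a torsion group. Hence $\beta^{t_\beta}\sim\varpi^{s_\beta}$ for some positive integers $t_\beta,s_\beta$. Raising these finitely many relations to suitable powers, we obtain a single $s\ge1$ such that
$$\beta^{t_\beta}\sim\varpi^s\quad\text{and}\quad(q-1)\mid t_\beta\qquad\text{for all }\beta\in\Sigma.\tag{3.3}$$
Neither $\ell$ nor $s$ depends on $E$.

*Step 4: conclusion.* Let $(\alpha_n)$ be a backward orbit in $\mathbb P^1(E)$, and put $\beta_n=\alpha_{mn}$. By Lemma 3.1, $\beta_n\in\mathfrak M$. Also $\beta_n\ne0$, since $g^n(\beta_n)=a\ne0$.

By (3.1), the sequence $v(\beta_n)$ is decreasing. If $v(\beta_{n_0})>1$, then (3.1) would give $v(a)\ge v(\beta_{n_0})+n_0>n_0$, which is false. So $v(\beta_n)\le1$ for $n\ge n_0$, and (3.2) gives
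$$\beta_n\sim b_e\beta_{n+1}^e\qquad(n\ge n_0).$$

Let $t$ be the exponent in (3.3) attached to $\beta_{n_0}\in\Sigma$. Since $(q-1)\mid t$, we have $b_e^t\sim1$. It follows that
$$\varpi^s\sim\beta_{n_0}^t\sim\big(\beta_{n_0+j}^{\,t}\big)^{e^j}\qquad(j\ge1).$$
The quotient of the two outer terms is a principal unit of the local field $L(\beta_{n_0+j})\subseteq E$. As $p\nmid e$, it is an $e^j$-th power in that field, by Hensel's lemma. So $\varpi^s$ is an $e^j$-th power in $E$, and hence an $\ell^j$-th power. ∎

**Proposition 3.3.** *Let $(f_i,a_i)$ be finitely many pairs, where $f_i\in L(z)$ has good reduction, $2\le\deg f_i<p$, and $a_i\in\mathbb P^1(L)$ is not periodic under $f_i$. Suppose that for each $i$, either $a_i$ is critical for $f_i$ or $\bar a_i$ is not periodic under $\bar f_i$.*

*Then there are $\sigma\in\operatorname{Gal}(\overline L/L)$ and $N\ge1$ such that $\sigma$ fixes no point of any of the sets $f_i^{-N}(a_i)$.*

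*Proof.* Let $J$ be the set of indices $i$ for which $\bar a_i$ is periodic. For $i\in J$, Lemma 3.2 gives a prime $\ell_i$ and an integer $s_i$. Its conclusion persists when $s_i$ is replaced by a multiple, so we may use one value $s$ for all $i\in J$.

Choose $j\geq1$ with $2^j>s$, and put $M=\prod_{i\in J}\ell_i^{\,j}$. This integer is prime to $p$. Let $\zeta$ be a primitive $M$-th root of unity, and choose $\rho$ with $\rho^M=\varpi$.

The field $L_1=L(\zeta)$ lies in the maximal unramified extension $L^{\rm ur}$. The extension $L_1(\rho)/L_1$ is cyclic and totally ramified of degree $M$, so it is linearly disjoint from $L^{\rm ur}/L_1$. We can therefore choose $\sigma\in\operatorname{Gal}(\overline L/L_1)$ such that
$$\sigma|_{L^{\rm ur}}\text{ is the Frobenius of }L^{\rm ur}/L_1,\qquad \sigma(\rho)=\zeta\rho .$$
Let $E$ be the fixed field of $\sigma$. Its residue field equals that of $L_1$, so it is finite.

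We claim that no $a_i$ has a backward orbit in $\mathbb P^1(E)$. For $i\notin J$ this follows from Lemma 3.1. For $i\in J$, write $\ell=\ell_i$. The $\ell^j$-th roots of $\varpi^s$ are the elements
$$\eta\,\rho^{sM/\ell^j},\qquad \eta^{\ell^j}=1.$$
Each such $\eta$ lies in $L_1$. So $\sigma$ multiplies each of these roots by $\zeta^{sM/\ell^j}$, which differs from $1$ because $\ell^j\nmid s$. Thus $\varpi^s$ is not an $\ell^j$-th power in $E$, and Lemma 3.2 proves the claim.

For fixed $i$, the finite sets $f_i^{-n}(a_i)\cap\mathbb P^1(E)$ form an inverse system under $f_i$. By the claim, its inverse limit is empty. Hence one of these sets is empty, and so are all later ones. Take $N$ large enough for every $i$. ∎

## 4. From one prime to many

In this section $K$ is a finitely generated field of characteristic $0$. We need a version of the Lech–Cassels embedding lemma with prescribed reduction.

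**Lemma 4.1.** *Let $R$ be a model of $K$, smooth over $\mathbb Z$. Let $\mathfrak m$ be a maximal ideal with residue field $\kappa$ of characteristic $p$. Let $W$ be the ring of integers of the unramified extension of $\mathbb Q_p$ with residue field $\kappa$. Then $R\to\kappa$ lifts to an injective homomorphism $R\to W$.*

*Proof.* By smoothness, the completion of $R\otimes_{\mathbb Z}W$ at the kernel of its map to $\kappa$ is isomorphic to $W[[t_1,\dots,t_\delta]]$. This ring is flat over the domain $R$, so $R$ injects into it.

The zero set of a nonzero power series over $W$ is closed and nowhere dense in $(pW)^\delta$. Since $R$ is countable, Baire's theorem gives a point of $(pW)^\delta$ at which no nonzero element of $R$ vanishes. Evaluation at that point is the required homomorphism. ∎

Call a pair $(f,a)$ over $K$ **admissible** if $\deg f\ge2$, the point $a\in\mathbb P^1(K)$ is not periodic, and $a$ is either critical or preperiodic.

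**Proposition 4.2.** *Given finitely many admissible pairs $(f_i,a_i)$ over $K$, there is $N\ge1$ with the following property. Every model of $K$ can be shrunk to a model $R$, smooth over $\mathbb Z$, over which the $f_i$ have good reduction, and such that*
$$\bar a_i\notin\bar f_i^{\,N}\big(\mathbb P^1(R/\mathfrak m)\big)\quad\text{for all }i\tag{4.1}$$
*for all $\mathfrak m$ in a set of maximal ideals of positive density.*

Note that $N$ is chosen before the model.

*Proof. Step 1: a Galois element.* Choose an auxiliary model $R_1$, smooth over $\mathbb Z$, such that:

* each $f_i$ has good reduction over $R_1$, and $(\deg f_i)!$ is a unit;
* for each preperiodic $a_i$, its finite orbit lies in $R_1\cup\{\infty\}$, and differences of distinct finite points of that orbit are units.

The second condition ensures that a preperiodic $a_i$ remains non-periodic modulo every maximal ideal.

Take any maximal ideal of $R_1$. Lemma 4.1 embeds $K$ in a $p$-adic field $L$ over which the hypotheses of Proposition 3.3 hold. Extend the embedding to $\overline K\to\overline L$, and restrict to $\overline K$ the automorphism given by that proposition. We obtain $N\geq1$ and $\sigma\in\operatorname{Gal}(\overline K/K)$ such that $\sigma$ fixes no point of any of the sets $\Omega_i=f_i^{-N}(a_i)$.

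*Step 2: Chebotarev.* Let $K'/K$ be the finite Galois extension generated by all the $\Omega_i$. Shrink the given model to a model $R$, smooth over $\mathbb Z$, such that:

* the $f_i$ have good reduction over $R$, and $a_i\in R\cup\{\infty\}$;
* the integral closure $R'$ of $R$ in $K'$ is étale over $R$;
* each $\Omega_i$ lies in $R'\cup\{\infty\}$, and differences of distinct finite points of $\Omega_i$ are units.

Let $\mathfrak m'$, lying over $\mathfrak m$, have Frobenius $\sigma|_{K'}$. By Chebotarev's theorem, these $\mathfrak m$ have positive density.

By (2.1) and the last condition, reduction modulo $\mathfrak m'$ is a bijection of sets $\Omega_i\to\bar f_i^{-N}(\bar a_i)$. It carries the action of $\sigma$ to that of the Frobenius over $R/\mathfrak m$. Since $\sigma$ has no fixed point in $\Omega_i$, no point of $\bar f_i^{-N}(\bar a_i)$ is rational over $R/\mathfrak m$. ∎

**Proof of Theorem E.** The pairs $(f_i,c_i)$ are admissible. A periodic point of $\bar f_i$ in $\mathbb P^1(R/\mathfrak m)$ lies in $\bar f_i^N(\mathbb P^1(R/\mathfrak m))$. So (4.1) shows that no $\bar c_i$ is periodic. ∎

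Periodic critical points are handled through their non-periodic preimages, as in [B+]. For $f$ of degree at least $2$, let $\operatorname{Crit}(f)$ be its set of critical points. Let $Z(f)$ be the union of the cycles that contain a critical point, and put
$$A(f)=\big(\operatorname{Crit}(f)\cup f^{-1}(Z(f))\big)\setminus Z(f).$$
These sets are finite. Every point of $A(f)$ is non-periodic, and is critical or preperiodic.

**Proposition 4.3.** *Let $f_1,\dots,f_r\in K(z)$ have degree at least $2$, with $A(f_i)\cup Z(f_i)\subset\mathbb P^1(K)$. Let $x_i\in\mathbb P^1(K)$ have infinite orbit under $f_i$. Then there is $N$ such that every model of $K$ can be shrunk to a model, smooth over $\mathbb Z$, having a maximal ideal of good reduction modulo which*
$$\bar f_i^{\,n}(\bar x_i)\ne\bar c\qquad\text{for all }i,\ \text{all }n\ge N,\ \text{and all }c\in\operatorname{Crit}(f_i).$$

*Proof.* Write $A_i=A(f_i)$ and $Z_i=Z(f_i)$. Take $N$ from Proposition 4.2, applied to all the pairs $(f_i,a)$ with $a\in A_i$.

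Since $x_i$ has infinite orbit, $f_i^N(x_i)\notin Z_i$. Shrink the given model so that $x_i$, $f_i^N(x_i)$ and all points of $A_i\cup Z_i$ lie in the model or equal $\infty$. Shrink it further so that $f_i^N(x_i)$ is congruent to no point of $Z_i$ modulo any maximal ideal. Now apply Proposition 4.2 to this model, and choose $\mathfrak m$ satisfying (4.1).

Fix $i$ and put $y_n=\bar f_i^n(\bar x_i)$. By (4.1), $y_n\notin\bar A_i$ for all $n\ge N$. By construction, $y_N\notin\bar Z_i$. By (2.1),
$$\bar f_i^{-1}(\bar Z_i)\subseteq\bar A_i\cup\bar Z_i.$$
Induction gives $y_n\notin\bar A_i\cup\bar Z_i$ for all $n\ge N$. Since $\operatorname{Crit}(f_i)\subseteq A_i\cup Z_i$, the proposition follows. ∎

## 5. Proof of Theorems A and B

With Proposition 4.3 available, we can follow the $p$-adic method of [BGT1]. Fix $x\in X(k)$ and a closed subset $V\subseteq X$. Write $\pi=(\pi_1,\dots,\pi_r)$.

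**Step 1: reductions.** The hypotheses of Theorem B pass to iterates. For any $n_0\geq0$ and $m\geq1$, it suffices to prove the conclusion for $\Phi^m$ and each of the starting points $\Phi^{n_0+j}(x)$ with $0\le j<m$.

Suppose that some $\pi_i(x)$ is preperiodic under $f_i$. By the preceding remark we may assume that it is fixed. We then replace $X$ by the invariant fibre $\pi_i^{-1}(\pi_i(x))$, which satisfies the hypotheses over $(\mathbb P^1)^{r-1}$. By induction on $r$, we may therefore assume that every $\pi_i(x)$ has infinite orbit. In particular, no $f_i$ is constant.

Put
$$U=X\setminus\bigcup_i\pi_i^{-1}(\operatorname{Crit}f_i).$$
Maps $f_i$ of degree $1$ contribute nothing to this union.

We claim that $\Phi$ is étale on $U$. Let $w$ be a tangent vector at a point of $U$ with $d\Phi(w)=0$. Then $dF(d\pi(w))=0$, so $d\pi(w)=0$. Thus $w$ is tangent to a fibre of $\pi$, and the hypothesis on fibres gives $w=0$. Since $X$ is smooth of pure dimension, the claim follows.

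**Step 2: choice of a prime.** By spreading out (EGA IV, §8 and 17.7.8), there is a finitely generated ring $R\subset k$ containing $1/2$ such that:

* $X$ extends to a smooth quasi-projective $R$-scheme $\mathcal X$, the set $V$ to a closed subscheme $\mathcal V$, and $x$ to a section;
* $\Phi$, $\pi$ and the $f_i$ extend over $R$, with $\pi\circ\Phi=F\circ\pi$;
* $A(f_i)\cup Z(f_i)\subset R\cup\{\infty\}$ whenever $\deg f_i\ge2$;
* $\Phi$ is étale on the open set $\mathcal U\subseteq\mathcal X$ obtained by removing, for each $i$, the preimages under $\pi_i$ of the sections $c\in\operatorname{Crit}(f_i)$.

These properties persist under shrinking. Apply Proposition 4.3 to the maps $f_i$ of degree at least $2$ and the points $\pi_i(x)$. After shrinking, $R$ is smooth over $\mathbb Z$ and has a maximal ideal, with residue field $\kappa$ of characteristic $p\ge3$, such that
$$\overline{\Phi^n(x)}\in\mathcal U(\kappa)\qquad\text{for all }n\ge N.\tag{5.1}$$

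Base change along the embedding $R\to W$ of Lemma 4.1. Both $R\to k$ and $R\to W$ are injective. Hence $\Phi^n(x)\in V$ if and only if the corresponding $W$-point of $\mathcal X$ lies in $\mathcal V$.

The set $\mathcal X(\kappa)$ is finite, so the reduced orbit enters a cycle. By (5.1), this cycle lies in $\mathcal U$. Passing to an iterate and to later starting points as in Step 1, we may assume that $\Phi$ fixes $\bar x$ and is étale at $\bar x$.

**Step 3: interpolation.** By smoothness, the completed local ring of $\mathcal X_W$ at $\bar x$ is $W[[t_1,\dots,t_D]]$. The $W$-points reducing to $\bar x$ are thereby identified with $(pW)^D$. On these points $\Phi$ is given by some $\psi\in W[[t]]^D$ with $\psi(0)\in(pW)^D$. By étaleness, the linear part $\Lambda$ of $\psi$ lies in $\mathrm{GL}_D(W)$.

Put $H(u)=p^{-1}\psi(pu)$. Then $H\in W\langle u\rangle^D$ and
$$H(u)\equiv p^{-1}\psi(0)+\Lambda u\pmod p .$$
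The right side is an invertible affine transformation over the finite field $\kappa$, so it has finite order $b$. Thus $H^b(u)\equiv u\pmod p$ coefficientwise.

Let $pu_0$ be the coordinate vector of $x$. By the interpolation theorem, for each $0\le j<b$ there is $\theta_j\in W\langle s\rangle^D$ with
$$\theta_j(n)=H^{bn+j}(u_0)\qquad(n\ge0).$$
Let $h_1,\dots,h_\nu$ generate the ideal of $\mathcal V$ in $W[[t]]$. Then
$$\Phi^{bn+j}(x)\in V\iff h_\mu(p\,\theta_j(n))=0\ \text{ for all }\mu .$$
Each series $h_\mu(p\,\theta_j(s))$ lies in $W\langle s\rangle$. If all of them vanish identically, the condition holds for every $n$. Otherwise, by Strassmann's theorem, it holds for only finitely many $n$.

This proves Theorem B, and hence Theorem A. ∎

## 6. Proofs of the corollaries

**Proof of Corollary C.** (1) Let $\phi:(\mathbb P^1)^r\to\mathbb P^1$ be a morphism, with $\phi^*\mathcal O(1)=\mathcal O(n_1,\dots,n_r)$. The square of the first Chern class of this bundle is zero, so $n_in_j=0$ for $i\neq j$. Hence $\phi$ depends on at most one coordinate.

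Every endomorphism therefore has the form $\Phi(z)_i=g_i(z_{\tau(i)})$ for some self-map $\tau$ of $\{1,\dots,r\}$. After passing to an iterate, we may assume that $\tau\circ\tau=\tau$.

Let $F$ be the split map whose $j$-th component is $g_j$ if $j$ lies in the image of $\tau$, and the identity otherwise. Then $\Phi^{n+1}=\Phi\circ F^n$ for all $n\geq0$. Apply Theorem A to $F$ and $\Phi^{-1}(V)$.

(2) Factors on which $f_i$ is constant can be discarded after one iteration. Each remaining $f_i$ lifts to the normalization of $C_i$ and extends to its smooth completion. Replace $x$ by a lift, and $V$ by the closure of its preimage. The set of return times does not change.

By the Riemann–Hurwitz formula, a nonconstant endomorphism of a smooth projective curve of positive genus is étale. Absorb these factors into $Y$, and apply Theorem B to the projection $(\mathbb P^1)^{r'}\times Y\to(\mathbb P^1)^{r'}$. ∎

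**Proof of Corollary D.** Let $x$ and $y$ be the starting points of the two orbits, and let $K$ be a finitely generated field over which $f,g,x,y$ are defined. By Moriwaki [Mo], there is a height $h:\mathbb P^1(K)\to\mathbb R_{\ge0}$ such that sets of bounded height are finite, and $h\circ\phi=(\deg\phi)h+O(1)$ for each nonconstant $\phi\in K(z)$.

Tate's limit $\hat h_f=\lim d^{-n}h\circ f^n$ satisfies $\hat h_f=h+O(1)$ and $\hat h_f\circ f=d\,\hat h_f$. The same holds for $g$. Both orbits are infinite, so $\hat h_f(x)>0$ and $\hat h_g(y)>0$.

There are infinitely many pairs $(m,n)$, with $m,n\to\infty$, such that $f^m(x)=g^n(y)$. For these pairs,
$$d^m\hat h_f(x)-d^n\hat h_g(y)=O(1).$$
Hence $d^{m-n}$ converges to a positive limit, and $m-n$ is eventually constant. After moving $x$ or $y$ forward along its orbit, we have $f^n(x)=g^n(y)$ for infinitely many $n$.

Apply Theorem A to $(f,g)$ and the diagonal. The equality then holds along a progression $n=n_0+bj$, $j\geq 0$, with $b\geq1$. So $f^b$ and $g^b$ agree at the infinitely many points $f^{n_0+bj}(x)$, and therefore $f^b=g^b$. ∎
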